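\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\def\R{\mathbb R}
\def\pa{\partial}
\def\ep{\epsilon}
\def\vt{\vartheta}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\C{\mathcal C}
\def\F{\mathcal F}
\def\HH{\mathcal H}
\def\K{\mathcal K}
\def\M{\mathcal M}
\def\Q{\mathcal Q}
\def\RR{\mathcal R}
\def\Sy{\mathcal S}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Existence of the Blandford--Znajek monopole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a force-free plasma outside a Kerr black hole. In 1977 Blandford and Znajek proposed a steady magnetosphere of monopole type that extracts the rotational energy of the hole. It has been known through formal expansions and numerical computations, and its existence has been disputed. We prove that it exists for every sufficiently small spin. The solution passes smoothly through the horizon and both light surfaces, is magnetically dominated everywhere, and carries the predicted power to infinity.
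\end{abstract}

\maketitle

\section{Introduction}

The mechanism of Blandford and Znajek \cite{BZ} is the standard explanation of how a rotating black hole powers a jet. It has a very large physical literature, but we know of no existence theorem for its basic example, the monopole. The obstacle is an elliptic equation that degenerates on two unknown surfaces and contains two unknown functions of the solution.

The model is force-free electrodynamics for a two-form $F$:
\begin{gather}
dF=0,\label{max}\\
F_{\mu\nu}\nabla_\gamma F^{\gamma\nu}=0,\label{ff}\\
F_{\mu\nu}F^{\mu\nu}>0.\label{dom}
\end{gather}
Equation \eqref{ff} says that the field exerts no force on its own current. Condition \eqref{dom}, called magnetic dominance, allows the plasma to drift more slowly than light. The background is the Kerr metric with mass $M$ and spin $0<a<M$,
\[
g^{-1}=\frac1\Sigma\Big[\Delta\pa_r^2+\pa_\theta^2+\frac{(\pa_\phi+a\sin^2\theta\,\pa_t)^2}{\sin^2\theta}
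-\frac{((r^2+a^2)\pa_t+a\pa_\phi)^2}{\Delta}\Big],
\]
where $\Delta=r^2-2Mr+a^2$ and $\Sigma=r^2+a^2\cos^2\theta$. The horizon lies at the larger root $r_+$ of $\Delta$ and has angular velocity $\Omega_H=a/(r_+^2+a^2)$. Regularity at the future horizon refers to the ingoing coordinates given by $d\bar t=dt+(r^2+a^2)dr/\Delta$ and $d\bar\phi=d\phi+a\,dr/\Delta$.

We look for stationary axisymmetric fields
\begin{equation}\label{ansatz}
F=d\psi\wedge\eta+\frac{I(\psi)\Sigma}{\Delta\sin\theta}\,d\theta\wedge dr,\qquad \eta=d\phi-\Omega(\psi)\,dt .
\end{equation}
The level curves of the flux function $\psi(r,\theta)$ are the field lines, $\Omega$ is their angular velocity, and $I$ is the poloidal current. Let $G(r,\theta,\Omega)=g^{-1}(\eta,\eta)$. As we recall in Section 2, \eqref{max} and \eqref{ff} follow from the Grad--Shafranov equation
\begin{equation}\label{GS}
\pa_r(G\Delta\psi_r)+\frac{\pa_\theta(G\sin\theta\,\psi_\theta)}{\sin\theta}
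-\tfrac12G_\Omega\Omega'\,(\Delta\psi_r^2+\psi_\theta^2)+\frac{\Sigma\, II'}{\Delta\sin^2\theta}=0 .
\end{equation}
The coefficient $G$ changes sign on an inner and an outer \emph{light surface}. The functions $\Omega$ and $I$ have to be found so that $\psi$ is smooth across both.

For $a=0$ there is the spherical solution $\psi=-\cos\theta$, $\Omega=I=0$. Blandford and Znajek computed its first formal correction. It involves the bounded solution of
\begin{equation}\label{Req}
\rho(\rho-2)R''+2R'-6R=-\frac{\rho+2}{\rho^2},\qquad 2<\rho<\infty .
\end{equation}
This function is known in closed form, with $R(2)=(6\pi^2-49)/72$ and $R(\infty)=0$; see \cite{BZ} or \cite[(20)--(23)]{GHO}. We prove the following.

\begin{theorem}\label{main}
There is $\alpha_0>0$ such that, whenever $0<\alpha=a/M<\alpha_0$, the system \eqref{max}--\eqref{dom} has a solution of the form \eqref{ansatz} on $\{r\ge r_+\}$ for which the following hold.

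$\bullet$ In ingoing coordinates $F$ extends to a neighborhood of $\{r\ge r_+\}$. It is of class $C^{1,1/2}_{\rm loc}$ there, axis included, and real analytic off the axis. In particular it is analytic across the horizon and the light surfaces, away from the axis.

$\bullet$ For each $r$, the function $\psi$ is odd about the equator and increases strictly from $-1$ to $1$. Every field line off the axis runs from the horizon to infinity, and $G$ changes sign at least twice along it.

$\bullet$ As $r\to\infty$, $\psi$ tends uniformly to a limit $\psi_\infty(\theta)$ that satisfies the outgoing radiation condition $I(\psi_\infty)=\Omega(\psi_\infty)\sin\theta\,\psi_\infty'$.

$\bullet$ Uniformly on $\{r\ge r_+\}$ as $\alpha\to0$,
\begin{align}
F_{\mu\nu}F^{\mu\nu}&=2\Sigma^{-2}\big(1+O(\alpha^2)\big),\label{F2}\\
\psi&=-\cos\theta+\alpha^2R(2r/r_+)\sin^2\theta\cos\theta+o(\alpha^2),\label{psiexp}\\
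\Omega&=\frac{\Omega_H}2\Big(1+\frac{67-6\pi^2}{144}\,\alpha^2(1-\psi^2)+o(\alpha^2)\Big).\label{Omexp}
\end{align}

$\bullet$ The outward flux of energy through a sphere of constant $r\ge r_+$ does not depend on $r$ and equals
\begin{equation}\label{power}
\dot E=\frac{2\pi}3\,\Omega_H^2\Big(1+\frac{67-6\pi^2}{90}\,\alpha^2+o(\alpha^2)\Big)>0 .
\end{equation}
\end{theorem}

The total magnetic flux is normalized to $4\pi$, and any other nonzero value is obtained by scaling $F$. Since the equator is a field line, $\operatorname{sgn}(\cos\theta)F$ is still closed. This is the \emph{split} monopole, which has no net magnetic charge and is supported by an equatorial current sheet. The solution is locally unique in the class in which we construct it (Proposition \ref{sol}). We make no claim about large spin or about stability.

The first exact rotating monopole, in flat space, is due to Michel \cite{Mi}. On Kerr, the explicit solutions of \cite{MD,BGJ} are null and so violate \eqref{dom}. Explicit non-null solutions are also known \cite{AMM}, but to our knowledge none is a regular magnetically dominated outflow on the whole exterior. The monopole has been computed numerically, for instance in \cite{Ko,CKP}. A general account of the subject is \cite{GJ}.

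The formal theory has had a less direct history. Tanabe and Nagataki \cite{TN} obtained the second coefficient in \eqref{power} and found that the series of \cite{BZ} breaks down at large $r$ at fourth order. Grignani, Harmark and Orselli \cite{GHO} argued that the monopole does not exist for small spin. Armas, Cai, Comp\`ere, Garfinkle and Gralla \cite{Ar} restored formal consistency by matching to a numerical solution at the scale $r\sim M/\alpha$ of the outer light surface. This approach was carried to higher order in \cite{Ca}, where terms containing $|\alpha|$ and $\log|\alpha|$ appear. These last two papers are the closest to ours. They construct finitely many terms of an expansion, partly numerically, and do not bound the remainder. Theorem \ref{main} produces an exact solution and so settles the question raised in \cite{GHO}.

Our method comes from the construction of rotating magnetic stars by Jang, Strauss and Wu \cite{JSW}. Following Lichtenstein \cite{Li}, they take as unknown a deformation of a spherical solution. They remove the axis singularity of the Grad--Shafranov operator by a lift to five dimensions, a device used earlier in \cite{Ni,FLS}, and they then invert a triangular linearization. We deform the field lines of the spherical monopole, and the same lift governs the deformation. Here, however, the perturbation is singular, because rotation creates the light surfaces. The new step is to take the deformation holomorphic in the half-plane $\re r>M$. The horizon and the light surfaces lie in its interior, while on its boundary line the equation does not degenerate. By Schwarz reflection it is enough to solve the imaginary part of the equation on that line, together with one equation on the horizon. This can be done with bounds independent of $a$.

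Section 2 sets up the problem and solves it, assuming three lemmas. Section 3 proves the two linear lemmas, and Section 4 proves the nonlinear one. Section 5 establishes the regularity of $F$ and magnetic dominance.

\section{Setup and outline}

The theorem is invariant under a constant rescaling of $g$, so we assume $M^2-a^2=1$. Then $a=\alpha+O(\alpha^3)$. We write
\[
b=a^2,\quad x=r-M,\quad \rho=x+1,\quad z=\log\tan\tfrac\theta2,\quad s=\sin\theta=\sech z .
\]
Thus $\Delta=x^2-1=\rho(\rho-2)$, and the horizon is $x=1$. Constants $C$ never depend on $a$.

We first recall the standard reduction to \eqref{GS}. The form \eqref{ansatz} is closed. In the coordinates $(t,r,z,\phi)$ we have $\sqrt{-g}=\Sigma s^2$ and
\[
\sqrt{-g}\,F^{zr}=I,\qquad \sqrt{-g}\,F^{kB}=V^k\eta^B,\qquad (V^r,V^z)=(\Delta s^2\psi_r,\psi_z),
\]
where $k\in\{r,z\}$ and $B\in\{t,\phi\}$. Hence $J^\nu=\pa_\mu(\sqrt{-g}F^{\mu\nu})$ has components $J^r=\pa_zI$, $J^z=-\pa_rI$ and $J^B=\pa_k(V^k\eta^B)$. It follows that $F_{B\nu}J^\nu=0$ and $F_{k\nu}J^\nu=(\eta_BJ^B+\Sigma II'/\Delta)\pa_k\psi$. So \eqref{ff} holds if
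\begin{equation}\label{GSz}
\pa_k(GV^k)-\tfrac12G_\Omega\Omega'\,V^k\pa_k\psi+\Sigma II'/\Delta=0,
\end{equation}
which is $s^2$ times \eqref{GS}. Explicitly,
\[
\Sigma G=\frac{A^2}{s^2}-\frac{K^2}{\Delta},\qquad A=1-a\Omega s^2,\qquad K=(r^2+b)\Omega-a=\Omega\Sigma-aA .
\]
The radial energy flux density is $-\sqrt{-g}F^{r\nu}F_{t\nu}=\Omega I\psi_z$. Therefore, for every $r$,
\begin{equation}\label{flux}
\dot E=2\pi\int_{-1}^1\Omega I\,d\psi .
\end{equation}

The spherical monopole is $\psi=\tanh z$. We label its field lines by $p\in\R$, or by the angle $\vt\in(0,\pi)$ with $p=\log\tan(\vt/2)$, and we put
\[
\sigma=\sin\vt=\sech p,\qquad c=\cos\vt=-\tanh p .
\]
Our unknown is the displacement $v(x,p)$ of these lines:
\begin{equation}\label{deform}
\psi=\tanh p\quad\text{on the curve}\quad z=p+v(x,p).
\end{equation}
To first order $\psi$ changes by $-\sigma^2v$. Thus $v$ is, up to a radial factor, the quotient that is lifted to five dimensions in \cite{JSW}. From now on $(x,p)$ are the independent variables, with
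\[
\pa_p=\sigma\pa_\vt,\qquad \pa_\psi=\sigma^{-2}\pa_p,\qquad T=\rho\,\pa_x .
\]
The subscripts $H$ and $\infty$ denote values at $x=1$ and $x=\infty$. We set
\[
w=v-v_\infty,\quad j=1+v_p,\quad q=\frac\sigma s=\cosh v-c\sinh v,\quad n=1+\Delta s^2v_x^2 .
\]

Next we eliminate the two free functions by defining
\begin{equation}\label{OmI}
\Omega=a\omega,\qquad I=\frac{a\sigma^2\omega}{j_\infty},\qquad
\omega=\Big(r_+^2+b+\frac{\Sigma_Hj_H}{j_\infty}\Big)^{-1}.
\end{equation}
Since $\psi_z=\sigma^2/j$, the formula for $I$ is the radiation condition. Let $\kappa=\omega-A/\Sigma$, so that $K=a\Sigma\kappa$. The formula for $\omega$ says that
\begin{equation}\label{Zn}
\frac\kappa j+\frac\omega{j_\infty}=0\quad\text{at }x=1,
\end{equation}
which is Znajek's horizon condition \cite{Zn}. Combining the two conditions in this way is the familiar circuit picture of \cite{MT}.

In the new variables, $j$ times the divergence of a planar field $(Y^r,Y^z)$ is $\pa_x(jY^r)+\pa_p(Y^z-v_xY^r)$. Also $jV^r=-\Delta s^2\sigma^2v_x$ and $V^z-v_xV^r=\sigma^2n/j$. Multiplying \eqref{GSz} by $-j\Sigma/\sigma^2$, we get
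\[
\Sigma\pa_x(G\Delta s^2v_x)-\Sigma\pa_\psi\Big(\frac{G\sigma^2n}j\Big)
-\Big(aA\Omega_p+\frac{KK_p}\Delta\Big)\frac nj-\frac{\Sigma^2j}{\Delta\sigma^4}II_p=0 .
\]
The parts of the two middle terms that contain $K$ add up to $b\Sigma^2\kappa\Delta^{-1}\pa_\psi(\sigma^2\kappa n/j)$. We insert $n=1+\Delta s^2v_x^2$ there and use $\sigma^{-4}\pa_p(\sigma^4f)=(\pa_p+4c)f$. The equation becomes
\begin{equation}\label{N}
N:=N_1+b(N_2+N_3)=0,
\end{equation}
where
\begin{align*}
N_1&=\Sigma\pa_x\Big(\frac{A^2\Delta v_x}\Sigma\Big)-\Sigma\pa_\psi\Big(\frac{A^2q^2n}{\Sigma j}\Big)-\frac{bA\omega_pn}j,\\
N_2&=-\Sigma\pa_x(\Sigma\kappa^2s^2v_x)+\Sigma^2\kappa\,\pa_\psi\Big(\frac{\sigma^2\kappa s^2v_x^2}j\Big),\\
N_3&=\frac{\Sigma^2j}{2\Delta}(\pa_p+4c)\Big(\frac{\kappa^2}{j^2}-\frac{\omega^2}{j_\infty^2}\Big).
\end{align*}
Here $s=\sigma/q$, $A=1-b\omega s^2$, $\Sigma=r^2+b-bs^2$ and $r=x+\sqrt{1+b}$. So \eqref{N} is an equation for $v$ alone.

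To obtain analyticity in $p$ we use Angenent's parameter trick \cite{An}. Let $N(b,\lambda,v)$ be the same expression with $\sigma$ and $c$ replaced everywhere, also in $\pa_\psi$, by $\sigma_\lambda=\sech(p+\lambda)$ and $c_\lambda=-\tanh(p+\lambda)$. For real $\lambda$, the shift $\tau_\lambda f(p)=f(p+\lambda)$ satisfies
\begin{equation}\label{shift}
N(b,\lambda,\tau_\lambda v)=\tau_\lambda N(b,0,v).
\end{equation}

We now introduce the function spaces, all of which are complex. In the variable $\vt$, with measure $d\vt$, let
\[
E_0=L^2(0,\pi),\quad E_1=H^1(0,\pi),\quad E_2=\{f\in H^2(0,\pi): f'(0)=f'(\pi)=0\}.
\]
The inequalities of Hardy and Cauchy--Schwarz give
\begin{equation}\label{hardy}
\|f_\vt/\sigma\|_{E_0}+\sup\big(|f|+\sigma^{-3/2}|f_p|\big)\le C\|f\|_{E_2}.
\end{equation}
For a Hilbert space $E$, let $\HH^0(E)$ be the Hardy space of holomorphic maps $f:\{\re x>0\}\to E$ with $\sup_{x_0>0}\int\|f(x_0+iy)\|^2dy<\infty$. With $\langle y\rangle^2=1+y^2$, define
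\begin{align*}
\HH^k(E)&=\{f: T^mf\in\HH^0(E)\text{ for }0\le m\le k\},\\
W^k(E)&=\{u:\langle y\rangle^m\pa_y^mu\in L^2(\R;E)\text{ for }0\le m\le k\}.
\end{align*}
The subspace of $W^k(E)$ consisting of odd functions of $y$ is $W^k_{\rm odd}(E)$. We put
\begin{gather*}
X_0=\HH^3(E_0)\cap\HH^2(E_1)\cap\HH^1(E_2),\qquad X=E_2\oplus X_0,\\
\B_0=\HH^1(E_0),\qquad \B=E_0\oplus\B_0,\qquad Z=E_0\times W^1_{\rm odd}(E_0).
\end{gather*}
In $X$ and $\B$ the first summand consists of functions independent of $x$. Thus $v=v_\infty+w$ is the splitting of $v\in X$.

Let $\Delta_{S^d}=\pa_\vt^2+(d-1)\cot\vt\,\pa_\vt$ be the zonal Laplacian of the sphere $S^d$. The two relevant linear operators are
\begin{align*}
P&=\Delta\pa_x^2+2\pa_x+\Delta_{S^4}-2,\\
P_\infty&=\Delta\pa_x^2+2\rho\pa_x+\Delta_{S^6}=P+2(x\pa_x+1+\cot\vt\,\pa_\vt).
\end{align*}
The first is the five-dimensional lift of the vacuum operator. The second takes over beyond the outer light surface.

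\begin{lemma}\label{nonlin}
On a neighborhood of the origin in $\mathbb C^2\times X$ there are bounded holomorphic maps $\RR$ into $\B$ and $\Q$ into $\B_0$ such that
\[
N(b,\lambda,v)=\RR(b,\lambda,v)+b\sigma^2\rho^2\Q(b,\lambda,v),\qquad \RR(0,\lambda,0)=0,\qquad \Q(b,\lambda,0)=0 .
\]
At the origin, with a bounded linear operator $B:X\to\B_0$,
\[
\pa_v\RR=P,\qquad \pa_b\RR=-\frac{\rho+2}{\rho^2}\,c,\qquad (\pa_v\Q)v=-\frac{\Delta}{64\rho^2}P_\infty w+\frac1\rho Bv .
\]
\end{lemma}

The proof is in Section 4. The factor $b\sigma^2\rho^2$ is unbounded, so the second term must be kept in the linear part. For $0\le\ep\le1$ we therefore define
\[
L_\ep v=Pv-\ep^2\sigma^2\Delta\,P_\infty w ,
\]
and we will take $\ep=a/8$. The principal part of $L_\ep$ carries the factor $1-\ep^2\sigma^2\Delta$, which vanishes on a model light surface. On the line $x=iy$, however, this factor equals
\[
D=1+\ep^2\sigma^2\langle y\rangle^2\ge1 .
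\]
This leads us to put
\[
f^\sharp(y)=\frac{f(iy)-f(-iy)}{2i},\qquad \Pi_\ep f=\big(f|_{x=1},\ f^\sharp/D\big).
\]

\begin{lemma}\label{reflect}
If $f\in\rho^2\B_0$ and $\Pi_\ep f=0$, then $f=0$. This applies in particular to $f\in\B$. For $f\in\B$ and $f_0\in\B_0$ we have, uniformly in $0\le\ep\le1$,
\begin{gather*}
\|\Pi_\ep f\|_Z\le C\|f\|_\B,\qquad \|\Pi_\ep(\ep^2\sigma^2\rho^2f_0)\|_Z\le C\|f_0\|_{\B},\\
\|\Pi_\ep(\ep^2\sigma^2\rho f_0)\|_Z\le C\ep\|f_0\|_{\B}.
\end{gather*}
For fixed $f_0$, we also have $\Pi_\ep(\ep^2\sigma^2\rho^2f_0)\to0$ in $Z$ as $\ep\to0$.
\end{lemma}

\begin{lemma}\label{iso}
The operator $\Pi_\ep L_\ep:X\to Z$ is an isomorphism, and its inverse is bounded uniformly in $0\le\ep\le1$.
\end{lemma}

These two lemmas are proved in Section 3. With them we can solve \eqref{N}.

\begin{prop}\label{sol}
There is $\delta>0$ such that, for all small $a>0$, equation \eqref{N} has exactly one solution with $\|v\|_X\le\delta$. For real $x>0$ and $p\in\R$ this solution is real, real analytic, and odd in $p$. Moreover
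\begin{equation}\label{vbound}
\|\pa_p^kv\|_X\le C_ka^2\qquad(k\ge0).
\end{equation}
\end{prop}

\begin{proof}
Let $\ep=a/8$ and $\F(\lambda,v)=\Pi_\ep N(a^2,\lambda,v)$. By Lemmas \ref{nonlin} and \ref{reflect}, $\F$ is holomorphic with values in $Z$, it vanishes exactly when $N$ does, and
\[
\|\F(\lambda,0)\|_Z\le Ca^2,\qquad \|\pa_v\F(\lambda,v)-\Pi_\ep L_\ep\|\le C(a+|\lambda|+\|v\|_X).
\]
By Lemma \ref{iso} we can fix $\delta$ so that, for complex $|\lambda|<\delta$ and small $a$, the map $v\mapsto v-(\Pi_\ep L_\ep)^{-1}\F(\lambda,v)$ is a $\frac12$-contraction of the ball $\|v\|_X\le\delta$. Its fixed point $v^\lambda$ is holomorphic in $\lambda$, being a uniform limit of iterates. For every $\tilde v$ in the ball,
\begin{equation}\label{resid}
\|v^\lambda-\tilde v\|_X\le C\|\F(\lambda,\tilde v)\|_Z .
\end{equation}
In particular $\|v^\lambda\|_X\le Ca^2$. Put $v=v^0$.

For real $\lambda$, the shift $\tau_\lambda$ is composition with a smooth diffeomorphism of $0\le\vt\le\pi$. It is therefore bounded on $X$, uniformly for $|\lambda|<\delta$. By \eqref{shift} and uniqueness, $v^\lambda=\tau_\lambda v$ when $a$ is small. So $v(x,p+\lambda)$ extends holomorphically in $(x,\lambda)$, and Cauchy's estimates give \eqref{vbound}. Finally, $\overline{v(\bar x,p)}$ and $-v(x,-p)$ are also small solutions of \eqref{N}, so both equal $v$.
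\end{proof}

We close this section by computing the leading term of $v$. By Lemmas \ref{reflect} and \ref{iso} with $\ep=0$, there is $v_2\in X$ with $Pv_2=c(\rho+2)/\rho^2$. Lemma \ref{nonlin} gives
\[
\RR(b,0,bv_2)=O(b^2),\qquad \Q(b,0,bv_2)=b(\pa_v\Q)v_2+O(b^2).
\]
By the last assertion of Lemma \ref{reflect}, $\F(0,bv_2)=o(b)$. Thus \eqref{resid} yields $v=bv_2+o(b)$ in $X$.

We claim that $v_2=-R(\rho)c$ for $\rho\ge2$. By \eqref{Req}, $P(v_2+Rc)=0$. The coefficient $f$ of the $l$th zonal harmonic of $S^4$ in $v_2+Rc$ is therefore a bounded solution of
\[
\big((1-2/\rho)f'\big)'=(l+1)(l+2)\rho^{-2}f\quad\text{on }(2,\infty).
\]
The right side is integrable, so $(1-2/\rho)f'$ has limits at both ends. They vanish because $f$ is bounded. Multiplying by $\bar f$ and integrating gives $f=0$, which proves the claim.

Now $\psi=\tanh(z-v)$ gives \eqref{psiexp}, since $2r/r_+=\rho(1+O(b))$ and $R$ is continuous on $[2,\infty]$. We also have $j_\infty=1+o(b)$ and $j_H=1+bR(2)\sigma^2+o(b)$. Hence
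\[
\frac{\Omega_H}\Omega=1+\frac{\Sigma_Hj_H}{(r_+^2+b)j_\infty}=2+b\big(R(2)-\tfrac14\big)\sigma^2+o(b),
\]
which is \eqref{Omexp} because $\sigma^2=1-\psi^2$. Inserting this and $I=\sigma^2\Omega/j_\infty$ in \eqref{flux}, and using $\int\sigma^2d\psi=\frac43$ and $\int\sigma^4d\psi=\frac{16}{15}$, we obtain \eqref{power}. The remaining assertions of Theorem \ref{main} are proved in Section 5.

\section{The operator $L_\ep$}

We begin with the passage from the half-plane to its boundary. Let $\Lambda=|\pa_y|$ be the Fourier multiplier $|\xi|$.

\begin{lemma}\label{PW}
{\rm(a)} If $f\in\HH^0(E)$, then $\|f(x)\|\le C(\re x)^{-1/2}\|f\|_{\HH^0}$. If $f\in\HH^1(E)$, then $f$ is continuous on the closed half-plane, and $\sup\|f(x)\|+\|f(i\,\cdot)\|_{W^1}\le C\|f\|_{\HH^1}$.

{\rm(b)} The map $f\mapsto f^\sharp$ is an isomorphism of $\HH^k(E)$ onto $W^k_{\rm odd}(E)$. For $f\in\HH^2(E)$,
\[
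(f_x)^\sharp=-\Lambda f^\sharp,\qquad (xf_x)^\sharp=y\pa_yf^\sharp,\qquad (\Delta f_{xx})^\sharp=\langle y\rangle^2\pa_y^2f^\sharp .
\]
\end{lemma}

\begin{proof}
By the Paley--Wiener theorem, $\HH^0(E)$ consists of the Laplace transforms of functions $\hat f\in L^2(0,\infty;E)$, and
\[
f(x)=\int_0^\infty e^{-x\xi}\hat f(\xi)\,d\xi,\qquad f^\sharp(y)=-\int_0^\infty\sin(y\xi)\hat f(\xi)\,d\xi .
\]
The $\HH^k$ norm is equivalent to $\sum_{l\le m\le k}\|x^l\pa_x^mf\|_{\HH^0}$, and the $W^k$ norm is equivalent to $\sum_{l\le m\le k}\|y^l\pa_y^mu\|_{L^2}$. By Plancherel's theorem, each of $\|f\|_{\HH^k}$, $\|f(i\,\cdot)\|_{W^k}$ and $\|f^\sharp\|_{W^k}$ is equivalent to
\[
\sum_{l\le m\le k}\|\xi^m\pa_\xi^l\hat f\|_{L^2(0,\infty;E)} .
\]
No boundary terms arise at $\xi=0$, because dilated cutoffs show that $C_c^\infty(0,\infty;E)$ is dense for this norm. This proves the isomorphism, and the three identities follow by differentiation. The pointwise statements in (a) follow from the Cauchy--Schwarz inequality, which gives $\hat f\in L^1$ when $k=1$.
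\end{proof}

\begin{proof}[Proof of Lemma \ref{reflect}]
Let $f\in\rho^2\B_0$ and $f^\sharp=0$. By Lemma \ref{PW}(a) and Morera's theorem, $f$ extends to an even entire function with values in $E_0$. It is $O(1+|x|^2)$ in the plane and $o(x^2)$ on the real axis, so it is constant in $x$. If also $f(1)=0$, then $f=0$. The inclusion $\B\subset\rho^2\B_0$ is clear.

For the estimates, note that $\sharp$ annihilates functions independent of $x$. The multipliers
\[
\frac1D,\qquad \frac{\ep^2\sigma^2(1\pm iy)^2}D,\qquad \frac{\ep\sigma^2(1\pm iy)}D
\]
and their derivatives under $\langle y\rangle\pa_y$ are bounded uniformly in $\ep$. So the three bounds follow from Lemma \ref{PW}(a). The second multiplier and its derivative tend to zero pointwise as $\ep\to0$. Dominated convergence gives the last assertion.
\end{proof}

Let $v\in X$ and $u=w^\sharp$. On $x=iy$ the factor $-\ep^2\sigma^2\Delta=D-1$ is even in $y$, and at $x=1$ it vanishes. By Lemma \ref{PW}(b),
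\begin{equation}\label{tri}
\Pi_\ep L_\ep v=\Big((\Delta_{S^4}-2)v_\infty+(Pw)|_{x=1},\ \ \M_\chi u\Big),\qquad \chi=1-\frac1D,
\end{equation}
where
\[
\M_\chi u=\langle y\rangle^2u_{yy}-2\Lambda u+\Delta_{S^4}u-2u+2\chi\big(\pa_y(yu)+\cot\vt\,u_\vt\big).
\]
The parameter $\ep$ now enters only through $\chi$, which lies between $0$ and $1$. The next estimate uses nothing else about $\chi$. Let
\[
U^k=W^{k+2}(E_0)\cap W^{k+1}(E_1)\cap W^k(E_2),
\]
and let $\|\cdot\|$ be the norm of $L^2(dy\,d\vt)$.

\begin{lemma}\label{apriori}
There is an absolute constant $C$ such that $\|u\|_{U^0}\le C\|\M_\chi u\|$ for all $u\in U^0$ and every measurable $\chi(y,\vt)$ with $0\le\chi\le1$.
\end{lemma}

\begin{proof}
We may take $u$ real. By density we may also take it to be a finite sum of terms $\varphi(y)\cos l\vt$ with $\varphi\in C_c^\infty(\R)$. Put $f=\M_\chi u$, $\zeta=\pa_y(yu)$ and $e=2\chi-1$. Then $|e|\le1$ and
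\begin{equation}\label{split}
f=-\K u+\Delta_{S^5}u+e(\zeta+\cot\vt\,u_\vt),\qquad \K u=-\langle y\rangle^2u_{yy}+2\Lambda u+2u-\zeta .
\end{equation}
Integration by parts in $y$ gives $\int\zeta u=\frac12\int u^2$, $\int\zeta^2=\int y^2u_y^2$ and
\begin{equation}\label{Kpos}
\int u\,\K u\,dy=\int\big(u_y^2+\zeta^2+\tfrac12u^2+2u\Lambda u\big)dy\ge\int\big(u_y^2+\zeta^2+\tfrac12u^2\big)dy .
\end{equation}

We first test \eqref{split} with $-\sigma^4u$. Let $n_0,n_1,n_2,n_3$ be the norms of $u$, $\zeta$, $u_\vt$, $u\cot\vt$ in $L^2(\sigma^4dy\,d\vt)$. Then
\[
n_1^2+\tfrac12n_0^2+n_2^2-n_0n_1-n_2n_3\le\|f\|\,n_0 .
\]
Integrating $(\sigma^3c)_\vt=3\sigma^2c^2-\sigma^4$ against $u^2$ gives $3n_3^2\le n_0^2+2n_2n_3$. Hence
\[
n_2n_3\le\tfrac25n_3^2+\tfrac58n_2^2\le\tfrac2{15}n_0^2+\tfrac4{15}n_2n_3+\tfrac58n_2^2 ,
\]
and so $n_2n_3\le\frac2{11}n_0^2+\frac{75}{88}n_2^2\le\frac15n_0^2+n_2^2$. We conclude that
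\[
(n_1-\tfrac12n_0)^2+\tfrac1{20}n_0^2\le\|f\|\,n_0 .
\]
In particular $\|\sigma^2\zeta\|=n_1\le C\|f\|$.

Next we test \eqref{split} with $u_{\vt\vt}$, without a weight. We have $-\iint u_{\vt\vt}\K u=\iint u_\vt\K u_\vt$ and $4\iint\cot\vt\,u_\vt u_{\vt\vt}=2\|u_\vt/\sigma\|^2$. By \eqref{Kpos},
\[
\|u_{y\vt}\|^2+\|\zeta_\vt\|^2+\|u_{\vt\vt}\|^2+2\|u_\vt/\sigma\|^2
\le\big(\|f\|+\|\zeta\|+\|u_\vt/\sigma\|\big)\|u_{\vt\vt}\| .
\]
The product $\|u_\vt/\sigma\|\|u_{\vt\vt}\|$ is absorbed on the left, so
\[
\|u_{y\vt}\|+\|\zeta_\vt\|+\|u_{\vt\vt}\|+\|u_\vt/\sigma\|\le C(\|f\|+\|\zeta\|).
\]
Since $E_1$ embeds compactly in $E_0$, for every $\gamma>0$ we have $\|\zeta\|\le\gamma\|\zeta_\vt\|+C_\gamma\|\sigma^2\zeta\|$. Taking $\gamma$ small, we bound the four norms on the left, as well as $\|\zeta\|$ and $\|u\|\le2\|\zeta\|$, by $C\|f\|$.

Now \eqref{split} gives $\|\K u\|\le C\|f\|$. Then \eqref{Kpos} bounds $\|u_y\|=\|\Lambda u\|$, and the definition of $\K$ bounds $\|\langle y\rangle^2u_{yy}\|$. Since $\|yu_y\|=\|\zeta\|$ and $\|yu_{y\vt}\|=\|\zeta_\vt\|$, we have controlled the whole $U^0$ norm.
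\end{proof}

\begin{lemma}\label{Miso}
If $0\le\chi\le1$ and $\langle y\rangle|\chi_y|\le1$, then $\M_\chi:U^1\to W^1(E_0)$ is an isomorphism. Its inverse is bounded by an absolute constant.
\end{lemma}

\begin{proof}
Using $[y\pa_y,\Lambda]=-\Lambda$, we find
\begin{align*}
[\pa_y,\M_\chi]u&=2yu_{yy}+2\chi u_y+2\chi_y(\zeta+\cot\vt\,u_\vt),\\
[y\pa_y,\M_\chi]u&=-2u_{yy}+2\Lambda u+2y\chi_y(\zeta+\cot\vt\,u_\vt).
\end{align*}
Both are bounded in $L^2$ by $C\|u\|_{U^0}$, so $\M_\chi$ is bounded from $U^1$ to $W^1(E_0)$. Lemma \ref{apriori}, applied to $u$, $u_y$ and $yu_y$, gives $\|u\|_{U^1}\le C\|\M_\chi u\|_{W^1(E_0)}$.

The hypotheses on $\chi$ are convex. By the method of continuity it suffices to show that $\M_{1/2}=-\K+\Delta_{S^5}$ has dense range. Let $Y_l$ be the $l$th zonal harmonic of $S^5$, a polynomial of degree $l$ in $c$, and let $\varphi\in C_c^\infty(\R)$. By \eqref{Kpos} and the Lax--Milgram theorem, the equation $(\K+l(l+4))f=-\varphi$ has a solution $f\in W^1(\mathbb C)$. Solving this equation for $\langle y\rangle^2f''$ shows first that $f\in W^2(\mathbb C)$. Since $\Lambda$ maps $W^2$ into $W^1$, it then shows that $f\in W^3(\mathbb C)$. Thus $fY_l\in U^1$ and $\M_{1/2}(fY_l)=\varphi Y_l$. Such products span a dense subspace of $W^1(E_0)$.
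\end{proof}

\begin{proof}[Proof of Lemma \ref{iso}]
The operator \eqref{tri} is triangular. Its off-diagonal entry $w\mapsto(Pw)|_{x=1}$ is bounded and independent of $\ep$. The function $\chi=1-1/D$ satisfies the hypotheses of Lemma \ref{Miso} and is even in $y$, so $\M_\chi$ commutes with $y\mapsto-y$. By Lemma \ref{PW}(b), the map $w\mapsto\M_\chi w^\sharp$ is an isomorphism of $X_0$ onto $W^1_{\rm odd}(E_0)$ with uniformly bounded inverse.

It remains to invert $\Delta_{S^4}-2:E_2\to E_0$. For real $f\in E_2$,
\[
\int_0^\pi f''\,(\Delta_{S^4}-2)f\,d\vt=\int_0^\pi\big(f''^2+\tfrac32\sigma^{-2}f'^2+2f'^2\big)d\vt .
\]
This bounds $f''$ and $f'/\sigma$, and then $f$ itself, by $(\Delta_{S^4}-2)f$ in $E_0$. The range is therefore closed. It contains every polynomial in $c$, so it is all of $E_0$.
\end{proof}

\section{Differentiability of $N$}

This section contains the proof of Lemma \ref{nonlin}.

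\subsection{The coefficients}
Let $\A_0=\HH^1(E_1)$ and $\A=E_1\oplus\A_0$. Multiplication is bounded from $E_1\times E_k$ to $E_k$ for $k=0,1$. By the Leibniz rule and the supremum bound in Lemma \ref{PW}(a), $\A$ is a Banach algebra with unit, $\B$ is a module over it, and
\[
\A_0\B+\A\B_0\subset\B_0 .
\]
The derivation $\pa_p$ maps $\A$ to $\B$ and $\A_0$ to $\B_0$. The space
\[
\C=\{f\in\A:\pa_\psi f\in\B\},
\]
with the graph norm, is also a Banach algebra. It contains $c$, $1/\rho$ and $\sigma^2\A$. The evaluations $f\mapsto f_H$ and $f\mapsto f_\infty$ are bounded on it.

We have $\pa_\psi v=v_\vt/\sigma$ and $\pa_\psi v_p=v_{\vt\vt}+\cot\vt\,v_\vt$. So by \eqref{hardy} the following depend linearly and boundedly on $v\in X$:
\begin{equation}\label{list}
v,\ v_p\in\C,\qquad Tv,\ w_p\in\A_0,\qquad T^2v,\ \pa_\psi w,\ \pa_\psi w_p\in\B_0 .
\end{equation}
The functions $\sigma/\sigma_\lambda=\cosh\lambda-c\sinh\lambda$ and $c_\lambda$ are holomorphic in $\lambda$ near $0$ with values in $\C$, and the first is invertible. Hence the parameter $\lambda$ affects none of these mapping properties. We omit it from the notation below, and at the end we absorb the factor $(\sigma_\lambda/\sigma)^2$ into $\Q$.

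Put
\[
\Gamma=\frac{\Sigma}{\rho^2},\qquad h=\frac{\omega^2(j+j_\infty)}{j^2j_\infty^2},
\]
and note that $n=1+(1-2/\rho)\sigma^2q^{-2}(Tv)^2$. Products, entire functions and inversion near a nonzero constant are holomorphic operations in a Banach algebra. Therefore
\[
q,\quad j,\quad n,\quad \Gamma,\quad \omega,\quad A,\quad \kappa,\quad h
\]
are holomorphic functions of $(b,\lambda,v)$ near the origin, with values in $\C$. At the origin $q=j=n=\Gamma=A=1$, $\omega=\frac18$, $\kappa=\frac18-\rho^{-2}$ and $h=\frac1{32}$. The functions $q,\Gamma,A,\kappa$ depend on $x$ only through $v$ and $1/\rho$. So $Tq$, $T\Gamma$, $TA$ and $T\kappa$ are holomorphic with values in $\A$.

\subsection{The decomposition of $N$}
The first term is
\begin{equation}\label{N1}
N_1=\Gamma(T-1)\Big(\frac{A^2(1-2/\rho)Tv}{\Gamma}\Big)-\Gamma\pa_\psi\Big(\frac{A^2q^2n}{\Gamma j}\Big)-\frac{bA\omega_pn}j ,
\end{equation}
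which is holomorphic with values in $\B$. The second is $N_2=\sigma^2\rho^2Q_2$, where
\begin{equation}\label{Q2}
Q_2=-\Gamma(T+1)\Big(\frac{\Gamma\kappa^2\,Tv}{q^2}\Big)+\Gamma^2\kappa\,(\pa_p+4c)\Big(\frac{\kappa(Tv)^2}{q^2j}\Big).
\end{equation}
By \eqref{list}, $Q_2$ is holomorphic with values in $\B_0$.

For the third term we use the identity
\begin{equation}\label{diff}
\frac{\kappa^2}{j^2}-\frac{\omega^2}{j_\infty^2}=-\frac{A(\kappa+\omega)}{\rho^2\Gamma j^2}-hw_p .
\end{equation}
It gives
\begin{equation}\label{N3}
N_3=\frac{\rho^3}{\rho-2}\Phi,\qquad \Phi=\rho^{-2}\Phi_1+\sigma^2\Phi_2,
\end{equation}
with
\begin{align}
\Phi_1&=-\tfrac12\Gamma^2j\,(\pa_p+4c)\Big(\frac{A(\kappa+\omega)}{\Gamma j^2}\Big)\in\B,\notag\\
\Phi_2&=-\tfrac12\Gamma^2j\,\big(h\,\pa_\psi w_p+4ch\,\pa_\psi w+w_p\,\pa_\psi h\big)\in\B_0 .\label{Phi2}
\end{align}
Both depend holomorphically on $(b,\lambda,v)$.

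By \eqref{Zn}, $\Phi$ vanishes at $x=1$, so $N_3$ has no pole there. The operator $Sf=(f-f_H)/(x-1)$ is bounded on $\B$. Indeed, on $|x-1|\le\frac12$ this follows from Cauchy's estimates, and elsewhere $1/(x-1)$ and its $T$ derivative are $O(1/|\rho|)$. Dividing $\rho^3$ by $\rho-2$, we get
\[
N_3=(\rho^2+2\rho+4)\Phi+8S\Phi .
\]
Hence $N=\RR+b\sigma^2\rho^2\Q$ with
\[
\RR=N_1+b\big((1+2/\rho)\Phi_1+4\Phi+8S\Phi\big),\qquad \Q=Q_2+(1+2/\rho)\Phi_2 .
\]
These maps are holomorphic into $\B$ and $\B_0$, and they are bounded on a small neighborhood of the origin. Clearly $\Q=0$ when $v=0$, and $\RR=0$ when $b=0$ and $v=0$.

\subsection{The derivatives at the origin}
Let $b=\lambda=0$. To first order in $v$ we have $q^2n/j=1-2cv-v_p$. Since $\pa_\psi c=-1$,
\[
(\pa_v\RR)v=(T-1)\big((1-2/\rho)Tv\big)+\pa_\psi(2cv+v_p)=Pv .
\]
Similarly,
\[
(\pa_v\Q)v=-(T+1)\big((\tfrac18-\rho^{-2})^2Tw\big)-\tfrac1{64}(1+2/\rho)\Delta_{S^6}w .
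\]
Both this expression and $-\Delta P_\infty w/(64\rho^2)$ differ from $-\frac1{64}(T^2+T+\Delta_{S^6})w$ by $1/\rho$ times a bounded operator from $X$ to $\B_0$. This gives the stated form of $\pa_v\Q$.

Finally let $v=0$ and $\lambda=0$. Then $\RR=N$ and $N_2=0$, while
\[
N_1=bc\Big(\frac12-\frac2{\rho^2}\Big)+O(b^2),\qquad
N_3\big|_{b=0}=\frac{2c\rho^3}{\rho-2}\Big(\frac1{\rho^4}-\frac1{4\rho^2}\Big)=-c\,\frac{\rho+2}{2\rho}.
\]
So $\pa_b\RR=-c(\rho+2)/\rho^2$, and Lemma \ref{nonlin} is proved. \qed

\section{Regularity and magnetic dominance}

Let $v$ be the solution from Proposition \ref{sol}. In this section $x\ge\frac12$ is real and $\lambda=0$.

\subsection{Regularity of $F$}
Let $\Sy$ be the class of smooth functions $f(x,p)$, depending also on $a$, that satisfy
\[
|T^mf|\le C_m,\qquad |T^m\pa_p^kf|\le C_{km}\sigma^{3/2}\qquad(m\ge0,\ k\ge1)
\]
uniformly in small $a$. This is an algebra containing $c$ and $1/\rho$. It is preserved by $T$, $\pa_p$, $S$, evaluation at $x=1$, and composition with smooth functions. We combine \eqref{vbound}, \eqref{hardy} and Lemma \ref{PW}(a) with Cauchy's estimates on the disc of radius $x/2$ about $x$. The result is
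\begin{equation}\label{ptw}
v,\ v_\infty\in b\Sy,\qquad |w|\le Cb\,x^{-1/2}.
\end{equation}
Consequently
\begin{equation}\label{coef}
q,\ j,\ j_\infty,\ n,\ \Gamma,\ A,\ 8\omega,\ 32h,\ 8(\kappa+\rho^{-2})\ \in\ 1+b\Sy .
\end{equation}

In particular $j\ge\frac12$, so $(x,p)\mapsto(x,p+v)$ is an analytic diffeomorphism. Thus \eqref{deform} defines a function $\psi$ that is analytic off the axis, odd about the equator, and strictly increasing from $-1$ to $1$. The field \eqref{ansatz} solves \eqref{max} and \eqref{ff} for $x>1$ off the axis. The uniform convergence of $\psi$ follows from \eqref{ptw}, and the radiation condition holds by \eqref{OmI}. For fixed $p$, the quantity $\Sigma G=A^2/s^2-b\Sigma^2\kappa^2/\Delta$ is positive at $x=2$. It tends to $-\infty$ both as $x\downarrow1$ and as $x\to\infty$, so it changes sign at least twice.

In ingoing coordinates $\eta=d\bar\phi-\Omega\,d\bar t+K\,dr/\Delta$. Since $dz\wedge dr=j\sigma^{-2}d\psi\wedge dr$, we get
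\begin{equation}\label{Fin}
F=d\psi\wedge\big(d\bar\phi-\Omega\,d\bar t+\beta\,dr\big),\qquad
\beta=\frac{a\Sigma j}{\Delta}\Big(\frac\kappa j+\frac\omega{j_\infty}\Big).
\end{equation}
By \eqref{Zn}, $\beta$ is analytic across $x=1$ and belongs to $\Sy$. So $F$ is analytic off the axis in $x>\frac12$.

Near the northern axis we use the stereographic coordinates $\xi=e^{p+i\bar\phi}$ and $\Xi=e^{z+i\bar\phi}=e^v\xi$. The second is a smooth coordinate on spacetime, and $|\xi|$ is comparable to $\sigma$. A function $f\in\Sy$ has a smooth limit $f_0(x)$ at $\xi=0$. Locally in $x$, the derivatives of $f-f_0$ of order $k$ in $\xi$, and of any order in $x$, are $O(|\xi|^{3/2-k})$. Hence $f\in C^{1,1/2}$ and $f\xi\in C^{2,1/2}$.

It follows that $(x,\xi)\mapsto(x,\Xi)$ is a $C^{2,1/2}$ diffeomorphism, its differential being invertible also at $\xi=0$. In the coordinate $\xi$ the function $\psi$ is smooth, and $d\psi\wedge d\bar\phi$ is the round area form. So \eqref{Fin} shows that $F\in C^{1,1/2}_{\rm loc}$. The southern axis is treated in the same way. By continuity, \eqref{max} and \eqref{ff} hold on the axis and on the horizon.

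\subsection{Decay at infinity}
At large $r$ the electric and magnetic energy densities are both of order $r^{-2}$, while their difference should be of order $r^{-4}$. To determine its sign we need more decay than \eqref{ptw} provides.

\begin{lemma}\label{decay}
For $x\ge2$ we have $|w|+|w_p|+\sigma|Tw|\le C\sigma^{-1}\rho^{-2}$.
\end{lemma}

\begin{proof}
On bounded ranges of $\rho$ this follows from \eqref{ptw}. By \eqref{N1} and \eqref{coef}, $|N_1|\le Cb\sigma^{-1/2}$ and $|\Phi_1|\le C$. So \eqref{N} and \eqref{N3} give
\[
\Big|Q_2+\frac\rho{\rho-2}\Phi_2\Big|\le C\sigma^{-5/2}\rho^{-2}\le C\sigma^{-3}\rho^{-2}.
\]
We regard the expression inside the absolute value as a linear operator $-\frac1{64}\mathcal E$ applied to $w$. By \eqref{Q2}, \eqref{Phi2} and \eqref{coef}, and because $w_p\pa_\psi h=h_pw_\vt/\sigma$, we can write
\[
\mathcal E=T^2+T+\Delta_{S^6}+e_1T^2+e_2T\pa_\vt+e_3\pa_\vt^2+e_4T+e_5\sigma^{-1}\pa_\vt ,
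\]
where the $e_k$ are real and $|e_k|+|Te_k|+|\pa_pe_k|\le C(b+1/\rho)$. There is no term of order zero.

On $0<\vt\le\pi/2$ we use the barrier $\Theta=\rho^{-2}(\sigma^{-1}+6c-2c^2)$. It satisfies $\sigma^{-1}\le\rho^2\Theta\le5\sigma^{-1}$ and
\[
\rho^2(T^2+T+\Delta_{S^6})\Theta=-3\sigma^{-3}+6\sigma^{-1}-4-24c(1-c)\le-\sigma^{-3}.
\]
The terms containing the $e_k$ contribute at most $C(b+1/\rho)\sigma^{-3}$ to $\rho^2\mathcal E\Theta$. Hence there is $\rho_0$, independent of small $a$, such that $\mathcal E$ is uniformly elliptic in $(\log\rho,\vt)$ and $\mathcal E\Theta\le-\frac12\sigma^{-3}\rho^{-2}$ for $\rho\ge\rho_0$.

For a large constant $C_1$, the functions $C_1\Theta\pm w$ satisfy $\mathcal E(C_1\Theta\pm w)<0$ and are positive at $\rho=\rho_0$. They are positive on the equator, where $w=0$, and they tend to $+\infty$ at the axis. By \eqref{ptw} their negative parts tend to zero uniformly as $\rho\to\infty$. A strict supersolution cannot have an interior minimum, so both are nonnegative. By symmetry, $|w|\le C\sigma^{-1}\rho^{-2}$ in both hemispheres.

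Finally, take a point with $\rho\ge2\rho_0$, and rescale the disc of radius $\sigma/2$ about it in the variables $(\log\rho,\vt)$ to unit size. The rescaled operator is uniformly elliptic, with uniformly Lipschitz leading coefficients and bounded lower order coefficients. The interior $W^{2,4}$ estimate \cite[Theorem 9.11]{GT} and Sobolev's inequality give, at the center,
\[
\sigma(|w_\vt|+|Tw|)\le C\big(\sup|w|+\sigma^2\sup|\mathcal Ew|\big)\le C\sigma^{-1}\rho^{-2},
\]
the suprema being taken over the disc.
\end{proof}

For fixed $a$, then, $\psi$ has no $1/r$ tail, although $R(\rho)\sim1/(4\rho)$. The argument against existence in \cite{GHO} equates these two tails. The limits $a\to0$ and $r\to\infty$ cannot be interchanged in that coefficient, in agreement with the formal analysis of \cite{Ar}.

\subsection{The sign of $F_{\mu\nu}F^{\mu\nu}$}
From \eqref{ansatz},
\[
\tfrac12F_{\mu\nu}F^{\mu\nu}=G\,g^{-1}(d\psi,d\psi)+\frac{I^2}{\Delta s^2},\qquad g^{-1}(d\psi,d\psi)=\frac{\sigma^4n}{\Sigma s^2j^2}.
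\]
Substituting for $G$ and $I$, we obtain
\[
\tfrac12\Sigma^2F_{\mu\nu}F^{\mu\nu}=\frac{A^2q^4n}{j^2}
-b\sigma^2q^2\Sigma^2\Big[\frac1\Delta\Big(\frac{\kappa^2}{j^2}-\frac{\omega^2}{j_\infty^2}\Big)+\frac{\kappa^2s^2v_x^2}{j^2}\Big].
\]
The first term is $1+O(b)$ by \eqref{coef}. For $1\le x\le2$ the bracket is bounded, by \eqref{Zn} and \eqref{coef}. For $x\ge2$ it is $O(\sigma^{-1}\rho^{-4}+\sigma^{-2}\rho^{-6})$, by \eqref{diff} and Lemma \ref{decay}. In both cases the second term is $O(b)$. By continuity the estimate extends to the axis. This proves \eqref{F2}, hence \eqref{dom}, and the proof of Theorem \ref{main} is complete. \qed

\begin{thebibliography}{99}

\bibitem{AMM} R. Adhikari, G. Menon and M. V. Medvedev, \emph{Non-null and force-free electromagnetic configurations in Kerr geometry}, arXiv:2310.14375.

\bibitem{An} S. B. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

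\bibitem{Ar} J. Armas, Y. Cai, G. Comp\`ere, D. Garfinkle and S. E. Gralla, \emph{Consistent Blandford--Znajek expansion}, JCAP 04 (2020), 009.

\bibitem{BZ} R. D. Blandford and R. L. Znajek, \emph{Electromagnetic extraction of energy from Kerr black holes}, Mon. Not. R. Astron. Soc. 179 (1977), 433--456.

\bibitem{BGJ} T. D. Brennan, S. E. Gralla and T. Jacobson, \emph{Exact solutions to force-free electrodynamics in black hole backgrounds}, Class. Quantum Grav. 30 (2013), 195012.

\bibitem{Ca} F. Camilloni, O. J. C. Dias, G. Grignani, T. Harmark, R. Oliveri, M. Orselli, A. Placidi and J. E. Santos, \emph{Blandford--Znajek monopole expansion revisited: novel non-analytic contributions to the power emission}, JCAP 07 (2022), 032.

\bibitem{CKP} I. Contopoulos, D. Kazanas and D. B. Papadopoulos, \emph{The force-free magnetosphere of a rotating black hole}, Astrophys. J. 765 (2013), 113.

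\bibitem{FLS} P. Federbush, T. Luo and J. Smoller, \emph{Existence of magnetic compressible fluid stars}, Arch. Ration. Mech. Anal. 215 (2015), 611--631.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{GJ} S. E. Gralla and T. Jacobson, \emph{Spacetime approach to force-free magnetospheres}, Mon. Not. R. Astron. Soc. 445 (2014), 2500--2534.

\bibitem{GHO} G. Grignani, T. Harmark and M. Orselli, \emph{Existence of the Blandford--Znajek monopole for a slowly rotating Kerr black hole}, Phys. Rev. D 98 (2018), 084056; arXiv:1804.05846.

\bibitem{JSW} J. Jang, W. A. Strauss and Y. Wu, \emph{Existence of rotating magnetic stars}, arXiv:2306.12553.

\bibitem{Ko} S. S. Komissarov, \emph{Direct numerical simulations of the Blandford--Znajek effect}, Mon. Not. R. Astron. Soc. 326 (2001), L41--L44.

\bibitem{Li} L. Lichtenstein, \emph{Untersuchungen \"uber die Gleichgewichtsfiguren rotierender Fl\"ussigkeiten, deren Teilchen einander nach dem Newtonschen Gesetze anziehen}, Math. Z. 36 (1933), 481--562.

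\bibitem{MT} D. Macdonald and K. S. Thorne, \emph{Black-hole electrodynamics: an absolute-space/universal-time formulation}, Mon. Not. R. Astron. Soc. 198 (1982), 345--382.

\bibitem{MD} G. Menon and C. D. Dermer, \emph{A class of exact solutions to the force-free, axisymmetric, stationary magnetosphere of a Kerr black hole}, Gen. Relativ. Gravit. 39 (2007), 785--794.

\bibitem{Mi} F. C. Michel, \emph{Rotating magnetospheres: an exact 3-D solution}, Astrophys. J. Lett. 180 (1973), L133.

\bibitem{Ni} W.-M. Ni, \emph{On the existence of global vortex rings}, J. Analyse Math. 37 (1980), 208--247.

\bibitem{TN} K. Tanabe and S. Nagataki, \emph{Extended monopole solution of the Blandford--Znajek mechanism: higher order terms for a Kerr parameter}, Phys. Rev. D 78 (2008), 024004.

\bibitem{Zn} R. L. Znajek, \emph{Black hole electrodynamics and the Carter tetrad}, Mon. Not. R. Astron. Soc. 179 (1977), 457--472.

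\end{thebibliography}

\end{document}
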